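\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{question}[theorem]{Question}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\sign}{\operatorname{sign}}
\newcommand{\Heis}{\operatorname{Heis}}
\newcommand{\ext}{{\textstyle\bigwedge}^{2}}

\title{The Mazur pattern acts nontrivially up to topological concordance}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Manchester showed that homotopically related satellite operators, such as the Mazur pattern $Q$ and the identity, agree modulo $(1)$-solvable knots, and gave evidence that they agree up to topological concordance. We show that they do not, and we find the exact step of the solvable filtration at which $Q$ departs from the identity. The knot $Q(J)\#-J$ is always $(2)$-solvable, and it is never $(2.5)$-solvable when $J$ is not algebraically slice. For every such $J$, the iterates $Q^n(J)$ generate a subgroup of infinite rank in the topological concordance group.

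The same method separates homotopically related operators of every nonzero winding number. It also produces knots with diffeomorphic $0$-traces which are not topologically concordant, even up to reversal, which disproves a conjecture of Miller--Piccirillo.
\end{abstract}

\maketitle

\section{Introduction}\label{Intro}

The \emph{Mazur pattern} $Q$ is among the simplest satellite operators of winding number one. Together with its axis it forms the two-bridge link $b(14,5)$ (see \cite[Proposition 4.3]{PX}). It takes the unknot $U$ to itself, and one crossing change in its clasp turns it into the identity operator. In this paper we show that it nevertheless moves many knots, the trefoil among them, up to topological concordance.

Knots are oriented, and $-K$ denotes the reversed mirror image of $K$. We write $E_K$ for the exterior of $K$, $M_K$ for its $0$-surgery, and $\mu_K,\lambda_K$ for its meridian and longitude. The topological concordance group is $\cC$, and $\cF_{(h)}$ is the subgroup of $(h)$-solvable knots.

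In the smooth category, Cochran--Franklin--Hedden--Horn \cite{CFHH} showed that $Q$ is not the identity on concordance classes. Ray \cite{Ray} showed that its iterates are distinct, and Chen \cite{Chen} found a knot whose iterates span a summand of infinite rank. None of these arguments applies to locally flat concordances. Indeed, $M_J$ and $M_{Q(J)}$ are homology cobordant rel meridian \cite{CFHH}, so the usual topological invariants of $J$ and $Q(J)$ agree. Moreover, Cochran--Friedl--Teichner \cite{CFT} proved that an operator is zero on $\cC$ if its axis is nullhomotopic in a slice disk complement for the pattern knot. This suggests that only the homotopy class of the axis should matter, and led Manchester to the following definition.

\begin{definition}[\cite{Man}]
The operators $P_0$ and $P_1$ given by links $K_0\cup\eta_0$ and $K_1\cup\eta_1$ are \emph{homotopically related} if there is a smooth concordance from $K_0$ to $K_1$ in whose exterior $\eta_0$ and $\eta_1$ are freely homotopic.
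\end{definition}

For example, all iterates $Q^n$ are homotopically related to the identity $Q^0$. The following question was raised by Ray, and is Question 1.3 of \cite{Man}.

\begin{question}\label{MainQuestion}
Do homotopically related operators induce the same function on $\cC$?
\end{question}

The main theorem of \cite{Man} is that $P_0(J)\#-P_1(J)$ is always $(1)$-solvable. It is also shown there that Casson--Gordon invariants and metabelian $\rho$ invariants do not obstruct its sliceness. Our main theorem answers Question \ref{MainQuestion} in the negative and gives the optimal degree of solvability for the Mazur pattern.

\begin{theorem}\label{Main}
Let $J$ be a knot and let $m\neq n$ be nonnegative integers.
\begin{enumerate}
\item The knot $Q^m(J)\#-Q^n(J)$ is $(2)$-solvable.
\item If $J$ is not algebraically slice, then $Q^m(J)\#-Q^n(J)$ is not $(2.5)$-solvable. In particular, $Q(J)$ is not topologically concordant to $J$.
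\item If $J$ is not algebraically slice, then for some $d\geq1$ the knots $Q^{kd}(J)$, $k\geq1$, are linearly independent in $\cC/\cF_{(2.5)}$. If $J$ is a nontrivial torus knot, then all of the knots $Q^k(J)$, $k\geq0$, are linearly independent in $\cC/\cF_{(2.5)}$.
\end{enumerate}
\end{theorem}

So $Q$ is the identity on $\cC/\cF_{(h)}$ if and only if $h\leq2$. Part (1) is a case of the following strengthening of Manchester's theorem, which is the case $k=0$ of (a).

\begin{theorem}\label{2solvable}
Let $P_0$ and $P_1$ be homotopically related by a concordance whose exterior has fundamental group $\pi$, and let $J$ be any knot.
\begin{enumerate}
\item[(a)] If $\eta_0\in\pi^{(k)}$, then $P_0(J)\#-P_1(J)$ is $(k+1)$-solvable. In particular, it is $(2)$-solvable when the winding number is zero.
\item[(b)] If the winding number is $\pm1$ and $\pi^{(1)}=\pi^{(2)}$, then $P_0(J)\#-P_1(J)$ is $(2)$-solvable.
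\end{enumerate}
\end{theorem}

The negative answer is not confined to winding number one.

\begin{theorem}\label{AllWinding}
Let $R$ be any satellite operator with nonzero winding number. Then there are infinitely many operators homotopically related to $R$ which all agree with $R$ on $\cC/\cF_{(2)}$, and which take the trefoil to pairwise distinct elements of $\cC/\cF_{(2.5)}$.
\end{theorem}

Theorem \ref{Main} shows that knots whose $0$-surgeries are homology cobordant rel meridian need not be topologically concordant. This is listed as an open question in \cite{Man}; for links, see Cha--Powell \cite{CP}. One can also ask about homeomorphic $0$-surgeries. Yasui \cite{Yas} and Miller--Piccirillo \cite{MP} showed that the $0$-surgery and the $0$-trace do not determine the smooth concordance class up to reversal. Miller--Piccirillo conjectured that the $0$-surgery does determine the topological concordance class up to reversal \cite[Conjecture 1.15]{MP}. Kegel--Motegi \cite{KM} recently gave topologically nonconcordant knots with the same $n$-trace for each $n\neq0$. We settle the case $n=0$.

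\begin{theorem}\label{Traces}
For every knot $J$ which is not algebraically slice, there are knots $K$ and $K'$ with orientation-preservingly diffeomorphic $0$-traces such that $K'$ is topologically concordant to $J$ and $K$ is not. Taking $J$ to be a torus knot gives infinitely many pairs which are not topologically concordant for any choice of orientations.
\end{theorem}

Finally, the Mazur pattern is not the identity on any term of the filtration.

\begin{theorem}\label{Deep}
For every $n\geq1$ there is an $(n)$-solvable knot $J$ such that $Q(J)$ is not topologically concordant to $J$.
\end{theorem}

The idea behind the obstruction is as follows. Metabelian representations kill the longitude $\lambda_J$ of the companion, and so they see the pattern only through $P(U)$. However, if $J$ is not algebraically slice, then Milnor duality forces $\lambda_J$ to survive in a Heisenberg-type quotient of the group of \emph{every} slice disk complement. The corresponding $\rho$ invariant sees the two-variable signature of the pattern link. To control the contribution of $J$ itself, we iterate the pattern until that signature exceeds a Cheeger--Gromov bound. This use of the bound goes back to Cochran--Teichner \cite{CT}, and the view of patterns as homology cylinders is that of Davis--Ray \cite{DR}.

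Two questions remain open. Outside the cases of Theorem \ref{2solvable}, we do not know whether Manchester's bound can be raised from $(1)$ to $(1.5)$ or $(2)$. We also do not know whether $Q$ fixes any nonzero element of $\cC$.

Section \ref{Background} collects background, and in Section \ref{Construction} we prove Theorem \ref{2solvable}. In Section \ref{Longitude} we show that the longitude survives, and in Section \ref{Rho} we establish formulas for the resulting $\rho$ invariants. Theorems \ref{Main} and \ref{AllWinding} are proved in Section \ref{Obstruction}, Theorem \ref{Traces} in Section \ref{SameTrace}, and Theorem \ref{Deep} in Section \ref{AlgSlice}.

\section{Background}\label{Background}

A satellite operator $P$ is given by a link $K\cup\eta$ with $\eta$ unknotted. If $E_P$ is the exterior of this link, then $E_{P(J)}=E_J\cup E_P$, where $\mu_J$ is glued to $\lambda_\eta$ and $\lambda_J$ to $\mu_\eta$. The winding number is $w=\operatorname{lk}(K,\eta)$. When $w=1$, the curves $\mu_J,\lambda_J$ are homologous in $E_P$ to $\mu_K,\lambda_K$ respectively. We will often use the decomposition $M_{K\#-J}=E_K\cup(T^2\times I)\cup-E_J$.

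\begin{definition}[\cite{COT}]
An \emph{$(n)$-solution} for $K$ is a compact oriented $4$-manifold $W$ with $\partial W=M_K$ such that $H_1(M_K)\to H_1(W)$ is an isomorphism and $H_2(W)$ has a basis of embedded surfaces $S_i,T_i$ with the following properties. Their normal bundles are trivial, they are disjoint except for one transverse point in each $S_i\cap T_i$, and their fundamental groups map into the derived subgroup $\pi_1(W)^{(n)}$. It is an \emph{$(n.5)$-solution} if in addition each $\pi_1(S_i)$ maps into $\pi_1(W)^{(n+1)}$.
\end{definition}

We allow topological manifolds, so that the exterior of a locally flat slice disk is an $(h)$-solution for every $h$. The solutions constructed in Section \ref{Construction} are smooth.

\begin{lemma}\label{Descends}
Every satellite operator $P$ induces a function on $\cC/\cF_{(h)}$.
\end{lemma}

\begin{proof}
Given an $(h)$-solution $W$ for $J\#-J'$, glue $E_P\times I$ to it along $T^2\times I\subset\partial W$. The result $W'$ has boundary $M_{P(J)\#-P(J')}$. By Mayer--Vietoris, $H_1(W')\cong\Z$ is generated by a meridian of $P(J)$, and $H_2(W)\to H_2(W')$ is an isomorphism. So the same surfaces make $W'$ an $(h)$-solution.
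\end{proof}

Let $\Lambda=\Q[t^{\pm1}]$. For a compact manifold $X$ with $H_1(X)=\Z$, put $\cA(X)=H_1(X;\Lambda)$. The element $t-1$ acts invertibly on $\cA(X)$, which is therefore finite dimensional over $\Q$. Write $\cA(K)=\cA(E_K)=\cA(M_K)$. A Seifert surface gives an expression $\lambda_K=\prod[a_i,b_i]$, and we set
\[\omega_K=\sum a_i\wedge b_i\in\ext\cA(K),\]
where exterior powers are taken over $\Q$. As a bilinear form on $\cA(K)^*$, this is the cup product form of the infinite cyclic cover. By Milnor duality \cite{Mil} it is nonsingular and $t$-invariant, so it determines a $t$-invariant symplectic form $\langle\cdot,\cdot\rangle$ on $\cA(K)$. A \emph{Lagrangian} is a $\Lambda$-submodule which equals its orthogonal complement. The knot $K$ is algebraically slice if and only if $\cA(K)$ has a Lagrangian \cite{Erle,Lev}.

Connected sum corresponds to orthogonal sum, and passing to $-K$ negates the form. For a satellite with $w\neq0$, a Seifert surface containing $|w|$ parallel Seifert surfaces for $J$ gives (see \cite{LM})
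\begin{equation}\label{SatModule}
\cA(P(J))=\cA(K)\oplus\bigoplus_{i=0}^{|w|-1}t^i\cA(J),\qquad
\omega_{P(J)}=\omega_K+\sign(w)\sum_{i=0}^{|w|-1}t^i\omega_J,
\end{equation}
where $t^w$ acts on $\cA(J)$ as its own deck transformation.

For a closed oriented $3$-manifold $M$ and a homomorphism $\phi\colon\pi_1(M)\to\Gamma$ to a countable group, let $\rho(M,\phi)\in\mathbb{R}$ be the von Neumann $\rho$ invariant \cite{CG}. We will use the following facts. A group is PTFA if it has a finite normal series with torsion-free abelian quotients.

\begin{itemize}
\item[(R1)] If $(M,\phi)$ bounds a $4$-manifold $V$ over $\Gamma$, then $\rho(M,\phi)=\sigma^{(2)}_\Gamma(V)-\sigma(V)$. The $L^2$-signature of a hermitian matrix over $\Z[\Z^r]$, with $\Z^r\subseteq\Gamma$, is the average of its signature over the torus $T^r$ \cite[Section 5]{COT}.
\item[(R2)] The number $\rho(M,\phi)$ depends only on $M$ and $\ker\phi$, and changes sign with the orientation of $M$ \cite[Section 5]{COT}.
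\item[(R3)] There is a constant $C(M)$ such that $|\rho(M,\phi)|\leq C(M)$ for all $\Gamma$ and $\phi$ \cite{CG}.
\item[(R4)] If $W$ is an $(n.5)$-solution for $K$, $\Gamma$ is PTFA with $\Gamma^{(n+1)}=1$, and $\phi$ extends over $W$, then $\rho(M_K,\phi)=0$ \cite[Theorem 4.2]{COT}.
\item[(R5)] If $W$ is a $(1)$-solution for $K$, then the kernel of $\cA(K)\to\cA(W)$ has half the dimension of $\cA(K)$ \cite[Theorem 4.4]{COT}.
\end{itemize}

\section{Construction of a (2)-solution}\label{Construction}

In this section we prove Theorem \ref{2solvable}. Let $X$ be the exterior of the concordance, which has the homology of a circle, and let $A\subset X$ be a generically immersed annulus from $\eta_0$ to $\eta_1$. As in \cite{Man}, the plan is to replace a neighborhood of the annulus with $E_J\times I$.

Suppose that $X'$ is obtained from $X$ by surgeries on nullhomologous circles in its interior. Suppose also that $A'\subset X'$ is an embedded annulus from $\eta_0$ to $\eta_1$, with a normal framing extending their $0$-framings. Put
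\[Y=X'\setminus\nu(A'),\qquad N=Y\cup_{T^2\times I}(E_J\times I),\]
where $\lambda_J$ is glued to the meridian of $A'$ and $\mu_J$ to the framed parallel of $\eta_0$.

\begin{lemma}\label{NLemma}
\begin{enumerate}
\item We have $\partial N=M_{P_0(J)\#-P_1(J)}$. There is a homology equivalence $N\to X'$ which is the identity on $Y$, and $H_1(\partial N)\to H_1(N)$ is an isomorphism.
\item Suppose that $\mu_J\in\pi_1(N)^{(i)}$ and $j\leq i+2$. Then any loop in $Y$ which lies in $\pi_1(X')^{(j)}$ also lies in $\pi_1(N)^{(j)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The boundary is $E_{P_0(J)}\cup(T^2\times I)\cup-E_{P_1(J)}$ by construction. There is a homology equivalence $E_J\to S^1\times D^2$ which is a homeomorphism on the boundary. Cross it with $I$, extend by the identity, and apply Mayer--Vietoris.

(2) The map $\pi_1(Y)\to\pi_1(X')$ is onto, and its kernel is normally generated by $\lambda_J$. Since $\mu_J$ normally generates $\pi_1(E_J)$ and $\lambda_J\in\pi_1(E_J)^{(2)}$, this kernel maps into $\pi_1(N)^{(i+2)}$.
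\end{proof}

\begin{proof}[Proof of Theorem \ref{2solvable}(a)]
Add local kinks to $A$ until its signed count of double points is zero, so that the $0$-framings extend over it. Replace a ball around each double point with a punctured $S^2\times S^2$, in which the Hopf link bounds disjoint disks formed by the two punctured factors. This gives $X'$ and $A'$.

Let $S_i,T_i$ be generic copies of the factors, meeting $A'$ transversely in points with distinct $I$-coordinates. Replace each disk in which they meet $\nu(A')$ by a Seifert surface in the corresponding level of $E_J\times I$. By Lemma \ref{NLemma}(1), the resulting surfaces form a basis of $H_2(N)$ with the required intersections and normal bundles. Their fundamental groups are normally generated by loops in $\pi_1(E_J)^{(1)}$. Induction using Lemma \ref{NLemma}(2) shows that $\mu_J\in\pi_1(N)^{(k)}$, so these loops lie in $\pi_1(N)^{(k+1)}$.
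\end{proof}

For (b) we must avoid Seifert surfaces altogether. We first make the annulus homologically invisible, following the method of Freedman--Kirby \cite{FK}.

\begin{lemma}\label{Annulus}
Under the hypotheses of Theorem \ref{2solvable}(b), we can choose $X'$ and $A'$ so that $H_2(X')$ has a basis of embedded surfaces $S_i,T_i$ with the intersections and normal bundles required of a solution, such that $H_1(S_i)$ and $H_1(T_i)$ map trivially to $H_1(X')$ and $S_i\cdot A'=T_i\cdot A'=0$.
\end{lemma}

\begin{proof}
Resolve the double points of $A$ to get an embedded oriented surface $\Sigma\subset X$ of genus $g$. Regard $S^3\times I$ as a subset of $S^4$, and cap off the unknots $\eta_0,\eta_1$ with disks to get a closed surface $\hat\Sigma\subset S^4$.

For a simple closed curve $\gamma\subset\hat\Sigma$, let $\gamma'$ be a pushoff with $\operatorname{lk}(\gamma',\hat\Sigma)=0$. Frame $\gamma'$ using the pushoff direction and the normal direction of $\gamma$ in $\hat\Sigma$. Surgery on $\gamma'$ creates a disk along which $\hat\Sigma$ can be compressed, and the surgered manifold is spin exactly when Rokhlin's quadratic form $q(\gamma)\in\Z/2$ vanishes. The Arf invariant of $q$ is zero for a surface in $S^4$ \cite{FK}. So there are disjoint curves $\gamma_1,\dots,\gamma_g\subset\Sigma$ which form half of a symplectic basis of $H_1(\hat\Sigma)$ and have $q(\gamma_i)=0$. Sliding $\gamma_i$ across the cap of $\eta_0$ changes its class in $H_1(X)$ by $\pm1$ and does not change $q$. We may therefore assume that each $\gamma_i$ is nullhomologous in $X$.

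Let $X'$ be the result of surgery on the $\gamma_i'$, and let $A'$ be the compressed surface. Then $X'$ is spin. The annulus $A'$ is homologous to $\Sigma$ rel boundary, so the $0$-framings extend over it.

Let $S_i$ be the belt spheres of the surgeries. Since $\gamma_i'\in\pi^{(1)}=\pi^{(2)}$, it bounds an immersed surface whose first homology maps trivially to $H_1(X)$. Cap this surface with the surgery disk to get $T_i$. The $S_i$ and $T_i$ form a basis of $H_2(X')$, and $T_i$ meets $S_i$ once and misses the other $S_j$. Also $S_i\cdot\Sigma=0$ and $T_i\cdot\Sigma=\pm\operatorname{lk}(\gamma_i',\hat\Sigma)=0$. As $X'$ is spin, we can add local kinks to make the normal bundle of $T_i$ trivial. Finally, remove all intersections and self-intersections among the $T_i$ by tubing into parallel copies of the $S_j$. This preserves the other properties.
\end{proof}

\begin{proof}[Proof of Theorem \ref{2solvable}(b)]
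Let $S$ be one of the surfaces from Lemma \ref{Annulus}. Pair up the points of $S\cap A'$ with opposite signs, and join each pair by an embedded arc in $A'$ which misses all other intersection points of the surfaces with $A'$. The core of $A'$ generates $H_1(X')$. So, by winding the arc around $A'$, we can arrange that it forms a nullhomologous loop with a path in $S$.

Tube $S$ to itself using the normal circle bundle of $A'$ over each arc. Do this for all of the surfaces, using a different radius for each arc, so that the tubes are disjoint even where the arcs cross. The new surfaces lie in $Y$ if $\nu(A')$ is thin enough, and they have the same homology classes and intersections as before. Their first homology maps trivially to $H_1(X')$. Since $\pi_1(X')$ is a quotient of $\pi$, their fundamental groups map into $\pi_1(X')^{(1)}=\pi_1(X')^{(2)}$. By Lemma \ref{NLemma}, with $i=0$ and $j=2$, the manifold $N$ is a $(2)$-solution.
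\end{proof}

For $Q^m$ and $Q^n$ we can use the product concordance of the unknot, which has $\pi=\Z$. This proves Theorem \ref{Main}(1).

\section{The longitude in a slice disk complement}\label{Longitude}

Let $\cB$ be a $\Lambda$-module of finite dimension over $\Q$. Let $Z(\cB)\subseteq\ext\cB$ be the generalized $1$-eigenspace of $t$, and let $p\colon\ext\cB\to Z(\cB)$ be the equivariant projection. Give $\Heis(\cB)=\cB\times Z(\cB)$ the multiplication
\[(a,z)(b,z')=\bigl(a+b,\;z+z'+\tfrac12p(a\wedge b)\bigr),\]
so that the commutator of these two elements is $p(a\wedge b)\in Z(\cB)$. Put
\[\Gamma(\cB)=\Heis(\cB)\rtimes\langle t\rangle.\]
This construction is functorial and takes injections to injections. The $t$-invariant vectors of $Z(\cB)$ are central in $\Gamma(\cB)$. If $Y$ is any subspace of such vectors, then $\Gamma(\cB)/Y$ is PTFA and has trivial third derived subgroup.

\begin{lemma}\label{Lift}
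Let $X$ be a knot exterior or a $(2)$-solution, let $\mu\in\pi_1(X)$ be a meridian, and let $f\colon\cA(X)\to\cB$ be a module map. There is a unique homomorphism $\phi_f\colon\pi_1(X)\to\Gamma(\cB)$ such that $\phi_f(\mu)=t$ and the composite $\pi_1(X)^{(1)}\to\Heis(\cB)\to\cB$ induces $f$.
\end{lemma}

\begin{proof}
Write $Z=Z(\cB)$. The map $f$ determines a homomorphism $\psi\colon\pi_1(X)\to\cB\rtimes\langle t\rangle$ with $\psi(\mu)=t$. The obstruction to lifting $\psi$ lies in $H^2(\pi_1(X);Z)\subseteq H^2(X;Z)$, where $\pi_1(X)$ acts on $Z$ through $\langle t\rangle$. There is an exact sequence
\[0\to\operatorname{Ext}^1_\Lambda(\cA(X),Z)\to H^2(X;Z)\to\operatorname{Hom}_\Lambda(H_2(X;\Lambda),Z)\to0.\]
Since $t-1$ is invertible on $\cA(X)$ and nilpotent on $Z$, both $\operatorname{Ext}^1_\Lambda(\cA(X),Z)$ and $\operatorname{Hom}_\Lambda(\cA(X),Z)$ vanish. So the obstruction is a module map $o\colon H_2(X;\Lambda)\to Z$.

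By the Wang sequence, $H_2(X;\Lambda)/(t-1)$ injects into $H_2(X;\Q)$. It is therefore generated by lifts of the surfaces $S_i,T_i$, of which there are none for a knot exterior. The map $o$ vanishes on these lifts, because the metabelian representation $\psi$ is trivial on their fundamental groups. Hence $\operatorname{im}o=(t-1)\operatorname{im}o$, and so $o=0$.

Thus a lift exists, and we can arrange that $\mu\mapsto t$ by changing it by a crossed homomorphism $\pi_1(X)\to\langle t\rangle\to Z$. Two such lifts differ by a crossed homomorphism which vanishes on $\mu$. Its restriction to $\pi_1(X)^{(1)}$ gives an element of $\operatorname{Hom}_\Lambda(\cA(X),Z)=0$, which proves uniqueness.
\end{proof}

For $X=E_K$, the formula for commutators gives
\begin{equation}\label{LongFormula}
\phi_f(\lambda_K)=p(f_*\omega_K)=f_*\omega_K,
\end{equation}
which is a central element.

Now let $W$ be a $(2)$-solution for $K$. From here on, $f\colon\cA(K)\to\cA(W)$ is the map induced by inclusion, $L$ is its kernel, and
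\[\phi\colon\pi_1(W)\to\Gamma=\Gamma(\cA(W))\]
is the homomorphism associated to the identity of $\cA(W)$. By uniqueness, $\phi$ restricts to $\phi_f$ on $\pi_1(E_K)$. Suppose that $\cA(K)=\bigoplus\cA_i$ is an orthogonal sum of submodules, and write $\omega_K=\sum\omega_i$ accordingly. Put $z_i=f_*\omega_i$, and let $L_i$ be the projection of $L$ to $\cA_i$.

\begin{lemma}\label{Survives}
The submodule $L$ is a Lagrangian, and the following hold.
\begin{enumerate}
\item The smallest subspace of $\cA(W)$ whose exterior square contains $z_i$ is $f(L_i)$.
\item We have $z_i=0$ if and only if $L\cap\cA_i$ is a Lagrangian of $\cA_i$.
\item If $z_i\neq0$, there is at most one $j\neq i$ with $z_i\in\ext f(\cA_j)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $\lambda_K$ is nullhomotopic in $M_K$, equation \eqref{LongFormula} gives $f_*\omega_K=0$. This says that $L^\perp\subseteq L$, and equality follows from (R5).

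(1) The functionals on $\cA(K)$ which factor through $f$ are the $\langle u,\cdot\rangle$ with $u\in L^\perp=L$. Contracting $z_i$ with a corresponding functional on $\cA(W)$ gives $\pm f(u_i)$, where $u_i$ is the component of $u$ in $\cA_i$.

(2) The orthogonal complement of $L_i$ in $\cA_i$ is $L\cap\cA_i$, which is contained in $L_i$. By (1), we have $z_i=0$ exactly when $L_i=L\cap\cA_i$. This is equivalent to $L\cap\cA_i$ being a Lagrangian, and also to $L_i$ being isotropic.

(3) Suppose that there are two such indices $j$ and $k$, and let $a,b\in L_i$. By (1), there are $a'\in\cA_j$ and $b'\in\cA_k$ such that $a-a'$ and $b-b'$ lie in $L$. Then $\langle a,b\rangle=\langle a-a',b-b'\rangle=0$. So $L_i$ is isotropic and $z_i=0$.
\end{proof}

\begin{remark}
In particular, if $J$ is not algebraically slice, then $\lambda_J$ is essential in every slice disk complement for $J\#-J$. So the sufficient condition for topological sliceness in \cite[Proposition 4.1]{Man} never holds for such a knot.
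\end{remark}

\section{$\rho$ invariants of satellite knots}\label{Rho}

The usual satellite formula for $\rho$ invariants requires the longitude of the companion to be in the kernel. In this section we give formulas which only require its image to be central.

Call an operator $P$ \emph{admissible} if it has winding number $1$ and $P(U)$ has Alexander polynomial $1$. Its pattern is homotopic to the core of the solid torus, and so can be obtained from the core by crossing changes. Hence $E_P$, with the meridians and longitudes on its boundary, is obtained from $T^2\times I$ by $\pm1$ surgery on nullhomotopic curves $c_1,\dots,c_r$ with pairwise linking numbers zero. Write $x,y$ for the classes of $\mu_J,\lambda_J$ in $\pi_1(T^2\times I)=\Z^2$. Let $B(x,y)$ be the hermitian matrix of equivariant linking numbers of the framed curves $c_j$ in the universal cover.

The matrix $B(x,y)$ presents the Alexander module of the link $K\cup\eta$, and $B(x,1)$ presents that of $P(U)$. In particular $\det B(x,1)=\pm1$, so $\sign B(x,1)$ is constant on the unit circle. Define
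\[\rho(P)=\int_{T^2}\bigl(\sign B(x,y)-\sign B(1,1)\bigr),\]
where $T^2$ has total measure $1$. The integrand is a form of the multivariable link signature of \cite{CF}. Lemma \ref{PatternFormula} below, applied to $M=T^3$, shows that $\rho(P)$ does not depend on the surgery description. Composing operators stacks the copies of $T^2\times I$ and takes the block sum of the matrices, so $P^n$ is admissible and
\[\rho(P^n)=n\rho(P).\]

\begin{lemma}\label{MazurRho}
The Mazur pattern is admissible and $\rho(Q)\neq0$.
\end{lemma}

\begin{proof}
One crossing change suffices, so $B$ is a single symmetric Laurent polynomial. Thus $B=\pm\Delta$, where $\Delta$ is the Alexander polynomial of $b(14,5)$, symmetrized so that $\Delta(1,1)=1$. The determinant of this link is $14=2|\Delta(-1,-1)|$, and symmetry gives $\Delta(-1,-1)\equiv\Delta(1,1)\pmod4$. Therefore $\Delta(-1,-1)=-7$. (Explicitly, up to inverting a variable, $\Delta=x+x^{-1}+y+y^{-1}-xy-x^{-1}y^{-1}-1$.) It follows that $|\rho(Q)|$ is twice the measure of the nonempty open set on which $\Delta<0$.
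\end{proof}

\begin{lemma}\label{PatternFormula}
Let $P$ be admissible, and let $M_P$ be obtained from a closed oriented $3$-manifold $M$ by replacing a copy of $T^2\times I$ with $E_P$. Let $\psi\colon\pi_1(M_P)\to G$ be a homomorphism to a countable solvable group such that $\psi(\mu_J)$ has infinite order and $\psi(\lambda_J)$ is central. Then $\psi$ is abelian on $\pi_1(E_P)$ and induces a homomorphism $\psi_0\colon\pi_1(M)\to G$ which agrees with $\psi$ outside $T^2\times I$. Moreover,
\[\rho(M_P,\psi)-\rho(M,\psi_0)=
\begin{cases}
\rho(P)&\text{if $\psi(\mu_J)$ and $\psi(\lambda_J)$ generate $\Z^2$,}\\
0&\text{if $\psi(\lambda_J)=1$.}
\end{cases}\]
\end{lemma}

\begin{proof}
Killing $\lambda_J=\mu_\eta$ in $\pi_1(E_P)$ gives the group of $P(U)$. That group has perfect commutator subgroup, so its solvable quotients are cyclic. Thus $\psi(\pi_1(E_P))$ is cyclic modulo a central subgroup, and hence abelian.

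Let $V$ be the cobordism from $M$ to $M_P$ obtained by attaching $2$-handles along the $c_j$. Then $\pi_1(V)=\pi_1(M)$, and this is the quotient of $\pi_1(M_P)$ by the dual curves. These are nullhomologous in $E_P$, so $\psi$ extends over $V$. Since the $c_j$ are nullhomotopic, $H_2(V;\Z G)=H_2(M;\Z G)\oplus(\Z G)^r$. The intersection form vanishes on the first summand and is $B(\psi(\mu_J),\psi(\lambda_J))$ on the second. The ordinary signature is $\sign B(1,1)$. Now apply (R1).
\end{proof}

Next we define a $\rho$ invariant for knot exteriors. Call $\psi\colon\pi_1(E_K)\to G$ \emph{central} if $\psi(\lambda_K)$ is central in $G$ and some homomorphism $G\to\Z$ takes $\psi(\mu_K)$ to $1$. Let $F$ be a once-punctured torus with $\pi_1(F)=\langle a,b\rangle$, and form the closed manifold
\[\hat E_K=E_K\cup(S^1\times F),\]
gluing $S^1$ to $\mu_K$ and $\partial F=[a,b]$ to $\lambda_K$. Let $\mathbb H$ be the integral Heisenberg group on $a$ and $b$, whose center is generated by $c=[a,b]$. Let $\hat G$ be the quotient of $G\times\mathbb H$ by the relation $\psi(\lambda_K)=c$. Since $c$ has infinite order, $G$ embeds in $\hat G$. The map $\psi$ extends in the evident way to $\hat\psi\colon\pi_1(\hat E_K)\to\hat G$, and we set
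\[\hat\rho(K,\psi)=\rho(\hat E_K,\hat\psi).\]
The kernel of $\hat\psi$ is determined by that of $\psi$, so $\hat\rho(K,\psi)$ depends only on $K$ and $\ker\psi$. Also $\hat\rho(-K,\psi)=-\hat\rho(K,\psi)$ and $|\hat\rho(K,\psi)|\leq C(\hat E_K)$.

\begin{lemma}\label{Additivity}
Let $K=K_1\#\cdots\#K_r$. If $\psi\colon\pi_1(M_K)\to G$ restricts to a central homomorphism $\psi_i$ on each $\pi_1(E_{K_i})$, then $\rho(M_K,\psi)=\sum\hat\rho(K_i,\psi_i)$.
\end{lemma}

\begin{proof}
We have $M_K=(S^1\times D)\cup\bigcup E_{K_i}$, where $D$ is a sphere with $r$ holes, $S^1$ is the common meridian, and $\partial D$ consists of the longitudes. Cap off $D$ with copies $F_1,\dots,F_r$ of $F$ to get a closed surface $\hat D$. Glue each $\hat E_{K_i}\times I$ to $(S^1\times\hat D)\times I$ along the copies of $S^1\times F_i$ in their top boundaries. This gives a cobordism $V$ from $(S^1\times\hat D)\sqcup\bigsqcup\hat E_{K_i}$ to $M_K$. Let $G^+$ be the quotient of $G\times\mathbb H^r$ which identifies $\psi(\lambda_{K_i})$ with the element $c$ of the $i$th factor. It contains $G$ and the groups defining the $\hat\rho(K_i,\psi_i)$, and $\psi$ and the $\hat\psi_i$ extend to a homomorphism $\pi_1(V)\to G^+$.

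Each map $H_1(S^1\times F_i;\Q)\to H_1(\hat E_{K_i};\Q)$ is injective. So by Mayer--Vietoris, $H_2(V;\Q)$ is carried by $\partial V$, and $\sigma(V)=0$. The $S^1$ factor has infinite order in $G^+$, so all $L^2$-Betti numbers of $S^1\times F_i$ over $G^+$ vanish. The same argument then gives $\sigma^{(2)}_{G^+}(V)=0$.

Finally, using the homomorphism to $\Z$, we see that the kernel of $\pi_1(S^1\times\hat D)\to G^+$ lies in $\pi_1(\hat D)$. Reflection of $S^1$ preserves this kernel and reverses orientation. So $S^1\times\hat D$ has vanishing $\rho$ invariant by (R2), and the lemma follows from (R1).
\end{proof}

\section{Obstructing (2.5)-solvability}\label{Obstruction}

Fix a knot $J$ and put $C=C(\hat E_J)$. Let $P_1,\dots,P_r$ be admissible, let $\epsilon_i=\pm1$, and suppose that $W$ is a $(2.5)$-solution for
\[K=\epsilon_1P_1(J)\#\cdots\#\epsilon_rP_r(J).\]
By \eqref{SatModule}, we have $\cA(K)=\bigoplus\cA_i$ with $\cA_i=\cA(J)$ and $\omega_i=\epsilon_i\omega_J$. Use the notation of Section \ref{Longitude}, and let $\phi_i$ be the restriction of $\phi$ to the $i$th copy of $\pi_1(E_J)$.

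In that copy, $\phi(\lambda_J)=p(f_*\omega_J)=\epsilon_iz_i$ is central. So $\phi$ is abelian on $\pi_1(E_{P_i})$, by the first paragraph of the proof of Lemma \ref{PatternFormula}, and hence $\phi_i(\mu_J)=t$. By Lemma \ref{Lift}, the map $\phi_i$ is the composite
\begin{equation}\label{Factors}
\pi_1(E_J)\to\Gamma(\cA(J))\to\Gamma(f(\cA_i))\subseteq\Gamma,
\end{equation}
in which the first map depends only on $J$.

Let $Y$ be a subspace of $t$-invariant vectors in $Z(\cA(W))$, and let $\phi_i^Y$ be the composite of $\phi_i$ with $\Gamma\to\Gamma/Y$. If $z_i\notin Y$, then $t$ and $z_i$ generate a copy of $\Z^2$ in $\Gamma/Y$. We now apply (R4), then Lemma \ref{Additivity}, and then Lemma \ref{PatternFormula} with $M=\hat E_J$. The result is
\begin{equation}\label{Key}
\sum_{i=1}^r\epsilon_i\,\hat\rho(J,\phi_i^Y)+\sum_{i\,:\,z_i\notin Y}\epsilon_i\,\rho(P_i)=0.
\end{equation}
If $J$ is not algebraically slice, then every $z_i$ is nonzero by Lemma \ref{Survives}(2).

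By Lemma \ref{MazurRho}, the following theorem completes the proof of Theorem \ref{Main}.

\begin{theorem}\label{General}
Parts (2) and (3) of Theorem \ref{Main} hold with $Q$ replaced by any admissible operator $P$ with $\rho(P)\neq0$.
\end{theorem}

\begin{proof}
Suppose that $P^m(J)=P^n(J)$ in $\cC/\cF_{(2.5)}$, where $m-n=s>0$. By Lemma \ref{Descends}, we have $P^{n+ks}(J)=P^n(J)$ in this group for all $k\geq1$. Equation \eqref{Key} with $r=2$ and $Y=0$ then gives $ks|\rho(P)|\leq2C$ for all $k$. This is impossible, which proves (2).

For (3), suppose that there is a nontrivial linear relation. We may write it as a $(2.5)$-solvable knot $K$ as above, with $P_i=P^{n_i}$, and with $\epsilon_i=\epsilon_j$ whenever $n_i=n_j$. Fix $i$, take $Y=\Q z_i$, and put
\[e_k=\hat\rho(J,\phi_k)-\hat\rho(J,\phi_k^Y),\qquad\text{so that } |e_k|\leq2C.\]
If $z_i\notin\ext f(\cA_k)$, then $z_k\notin Y$. In this case \eqref{Factors} also shows that $\phi_k$ and $\phi_k^Y$ have the same kernel, so $e_k=0$. By Lemma \ref{Survives}(3), this covers every index except $i$ and at most one other index $j$. Subtract equation \eqref{Key} for $Y$ from the same equation for the zero subspace. We obtain
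\begin{equation}\label{Difference}
\epsilon_i\bigl(n_i\rho(P)+e_i\bigr)+\epsilon_j\bigl(\chi n_j\rho(P)+e_j\bigr)=0.
\end{equation}
Here $\chi=1$ if $z_j\in Y$ and $\chi=0$ otherwise, and the second term is absent if there is no such $j$.

Choose $d$ with $d|\rho(P)|>4C$. If all of the exponents are positive multiples of $d$, then the total coefficient of $\rho(P)$ in \eqref{Difference} is a nonzero multiple of $d$. This is a contradiction, so the knots $P^{kd}(J)$, $k\geq1$, are independent.

Now let $J$ be a nontrivial torus knot, and allow any exponents $n_i\geq0$. The Alexander polynomial of $J$ is a product of distinct cyclotomic polynomials, so $\cA(J)$ has no nonzero isotropic submodule. (Anisotropy is used in a similar way in \cite{Dav}.) Hence $L\cap\cA_k=0$ and $L_k=\cA_k$ for every $k$, and the second map in \eqref{Factors} is injective. It follows that whenever $z_k\in Y$, the kernels of $\phi_k$ and $\phi_k^Y$ depend only on $J$. So in that case $e_k$ equals a constant $e$ depending only on $J$.

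Suppose that the index $j$ exists. Then $f(\cA_i)=f(\cA_j)$ by Lemma \ref{Survives}(1), so $L\cap(\cA_i\oplus\cA_j)$ is the graph of an isomorphism which negates the forms. This gives $z_j=-z_i$, and it gives $\epsilon_j=-\epsilon_i$ because $J$ has nonzero signature. Equation \eqref{Difference} now says that $n_i=n_j$, contrary to our choice of $K$.

Therefore $n_i\rho(P)=-e$ for every $i$. So all of the $n_i$ agree, and $K$ is a nonzero multiple of a single knot $P^n(J)$. Such a knot has nonzero signature, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{AllWinding}]
Let $R$ be given by $K\cup\eta$, with winding number $w\neq0$. Since $Q^n(U)=U$, the link of $R\circ Q^n$ is obtained by replacing $\eta$ with a curve in $\nu(\eta)$ homotopic to the core. So $R\circ Q^n$ is homotopically related to $R$. It agrees with $R$ on $\cC/\cF_{(2)}$ by Theorem \ref{Main}(1) and Lemma \ref{Descends}.

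Let $J$ be the trefoil, and let $W$ be a $(2.5)$-solution for $R(Q^m(J))\#-R(Q^n(J))$. By \eqref{SatModule}, each copy of $J$ contributes an orthogonal summand $\bigoplus_i t^i\cA(J)$ to the Alexander module. Up to sign, the signature function of this summand is $\zeta\mapsto\sigma_J(\zeta^w)$, so it has no Lagrangian. By Lemma \ref{Survives}(2), we have $\sum_it^if_*\omega_J\neq0$.

On vectors fixed by $t^w$, the projection $p$ is the average over the powers of $t$. So for each copy of $J$,
\[\phi(\lambda_J)=p(f_*\omega_J)=\frac1{|w|}\sum_{i=0}^{|w|-1}t^if_*\omega_J\]
is a nontrivial central element. Since $\phi(\mu_J)$ maps to $t^w$ in $\langle t\rangle$, the two elements generate $\Z^2$. Applying (R4) and then Lemma \ref{PatternFormula} twice gives
\[|m-n|\,|\rho(Q)|\leq C(M_{R(J)\#-R(J)}).\]
Thus the operators $R\circ Q^{kd}$, $k\geq0$, have the required properties when $d$ is large.
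\end{proof}

\section{Knots with the same trace}\label{SameTrace}

A winding number one pattern $P\subset S^1\times D^2$ is \emph{dualizable} if its exterior in $S^1\times S^2$ is a solid torus. Miller--Piccirillo \cite[Sections 3 and 4]{MP} showed that such a pattern has a dual $P^*$, and that $P(J)$ and $P^*(U)\#J$ have orientation-preservingly diffeomorphic $0$-traces for every $J$. The construction below is in the spirit of Piccirillo's construction for knots of unknotting number one \cite{Pic}.

\begin{lemma}\label{Dualizable}
There is an admissible dualizable pattern $P$ with $\rho(P)\neq0$.
\end{lemma}

\begin{proof}
In $T^2\times I$, take straight curves $\gamma_0\subset T^2\times\{\frac14\}$ and $\gamma_1\subset T^2\times\{\frac34\}$ representing $x$ and $x^{-1}$. Let $c$ be their band sum along any band whose interior lies between these two levels, and give this nullhomotopic curve framing $+1$.

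Dehn fill $T^2\times\{0\}$ along $x$. In the resulting solid torus, $\gamma_0$ bounds a disk whose interior misses the band and $\gamma_1$. So $c$ is isotopic to $\gamma_1$, and is therefore an unknot in a ball. Surgery on $c$ thus gives back the same solid torus, and the core of the filling becomes a winding number one pattern $P$. Its exterior $E_P$ is the result of surgery on $c\subset T^2\times I$. The exterior of $P$ in $S^1\times S^2$ is obtained by filling $T^2\times\{1\}$ along $x$ instead. By the symmetric argument this is also a solid torus, so $P$ is dualizable.

For the untwisted vertical band, $c$ bounds a disk in $T^2\times I$, and $B=1$. Now pass the band through itself, along a loop representing $g\in\Z^2$. A lift of $c$ to the universal cover runs along one lift of the band and back along its translate by $x$. So the four resulting crossing changes of $c$ alter $B$ by
\[\pm(1-x)(1-x^{-1})(g+g^{-1}),\]
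and either sign can be realized. Do this once with $g=y$ and sign $+$, and once with $g=1$ and sign $-$. Then
\[B(x,y)=1-(2-x-x^{-1})(2-y-y^{-1}).\]
Since $B(x,1)=1$, the pattern is admissible. Since $B(-1,-1)=-15$, we have $\rho(P)<0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Traces}]
With $P$ as in Lemma \ref{Dualizable}, put $K=P(J)$ and $K'=P^*(U)\#J$. These knots have the same $0$-trace. The knot $P^*(U)$ has the same $0$-surgery as $P(U)$, so it has Alexander polynomial $1$ and is topologically slice \cite[Theorem 11.7B]{FQ}. Hence $K'$ is topologically concordant to $J$, while $K$ is not, by Theorem \ref{General}. If $J$ is a torus knot, then it is isotopic to its reverse, so the reverse of $K'$ is also topologically concordant to $J$.
\end{proof}

\section{Algebraically slice companions}\label{AlgSlice}

If $J$ is algebraically slice, its longitude may die in $\Gamma$. When it does, Lemma \ref{Survives} splits the Lagrangian, and we can hope to obstruct the sliceness of $J$ on its own. We carry this out for the knots of Cochran--Harvey--Leidy \cite{CHL}, adapting their induction.

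Let $R(K)$ be the knot obtained from $9_{46}$ by tying both bands of its standard genus one Seifert surface into $K$. Let $\alpha,\beta\subset E_{R(K)}$ be the meridians of the two copies of $K$. These curves generate $\cA(R(K))$ and have nonzero Blanchfield pairing. That is, their equivariant linking number is a rational function $\ell(t)\notin\Lambda$.

Write $\rho_0(K)$ for the average of the Levine--Tristram signature function. We will use the following case of \cite[Lemma 2.3]{CHL}. Suppose that a representation to a torsion-free group is abelian on a knot exterior $E_K$ in a closed $3$-manifold. Then replacing $E_K$ by a solid torus lowers the $\rho$ invariant by $\rho_0(K)$ if the meridian has nontrivial image, and does not change it otherwise.

\begin{proof}[Proof of Theorem \ref{Deep}]
Choose $J_0$ with Arf invariant zero and $|\rho_0(J_0)|>C(M_{R^n(U)})$, for instance a sum of a large even number of trefoils. Put $J_i=R(J_{i-1})$ and $J=J_n$. This knot is $(n)$-solvable \cite{CHL}.

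Suppose that $Q(J)$ is topologically concordant to $J$. Then so is $J'=Q^k(J)$ for every $k$. Choose $k$ with $k|\rho(Q)|>2C(\hat E_J)$, and let $W$ be a slice disk exterior for $J\#-J'$. Equation \eqref{Key} with $Y=0$ forces $z_2=0$, and hence $z_1=0$. By Lemma \ref{Survives}(2), the Lagrangian $L$ is the sum of Lagrangians of $\cA_1$ and $\cA_2$. In particular, the map $\cA_1\to\cA(W)/f(\cA_2)$ is nonzero.

Let $G$ be the quotient of $\pi_1(W)$ by the normal closure of $\pi_1(E_{J'})^{(1)}$. Let $G_j$ be its rational derived series, so that $G_0=G$ and $G_{j+1}$ is the kernel of $G_j\to H_1(G_j;\Q)$. The groups $G/G_j$ are PTFA. We claim that for each $1\leq j\leq n$, some copy of $E_{J_{n-j}}$ in $E_J$ has its meridian in $G_j\setminus G_{j+1}$. For $j=1$ this follows from the previous paragraph, since $H_1(G_1;\Q)=\cA(W)/f(\cA_2)$.

Suppose that $j<n$ and that $X$ is such a copy, with meridian $m$. Put $\Pi=G/G_{j+1}$ and $\Pi'=\Pi^{(1)}$. The image of $\pi_1(X)$ in $\Pi$ is the infinite cyclic group generated by $m\in\Pi'$. The curves $\alpha,\beta\subset X$ lie in $G_{j+1}$, and we must show that they do not both lie in $G_{j+2}$. Suppose that they do. Then their classes in $H_1(W;\Q\Pi)$ come from $H_1(E_{J'};\Q\Pi)$.

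Let $\K$ be the skew field of fractions of $\Q\Pi'$, let $t\in\Pi$ be the meridian of $J$, and consider the rings of skew Laurent series
\[\cR_\pm=\Q\Pi'((t^{\pm1}))\subset\K((t^{\pm1})).\]
Both contain $\Q\Pi$ and the field $\Q(t)$, and the involution interchanges them. Since $\pi_1(E_{J'})$ has image $\langle t\rangle$, we have $H_1(E_{J'};\cR_\pm)=0$. So $\alpha$ and $\beta$ bound $2$-chains $a$ and $b$ in $W$ with coefficients in $\cR_+$ and $\cR_-$ respectively, and the equivariant intersection number $a\cdot b$ lies in $\cR_+$.

The two curves also bound chains $a_0,b_0$ in $X$ with coefficients in $\Q(m)\subseteq\K$. The meridian $S^1\to W$ is a homology equivalence and $\Pi$ is PTFA, so $H_2(W;\K((t)))=0$ by \cite[Proposition 2.10]{COT}. Thus the cycles $a-a_0$ and $b-b_0$ have intersection number zero. Pushing them to different depths in a collar of $\partial W$, we see that $a\cdot b=\pm\ell(m)$. Hence $\ell(m)\in\K\cap\cR_+=\Q\Pi'$. But $\Q\Pi'$ is free over $\Q[m^{\pm1}]$ with a basis containing $1$, so $\ell\in\Lambda$. This contradiction proves the claim.

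Finally, let $\psi\colon\pi_1(W)\to G/G_{n+1}$ be the quotient map. It is abelian on $E_{J'}$ and on all $2^n$ copies of $E_{J_0}$. By the claim, it is nontrivial on $s\geq1$ of these copies. Replacing all of these exteriors with solid tori and using (R4), we get
\[0=\rho(M_{J\#-J'},\psi)=\rho(M_{R^n(U)},\psi_0)-\rho_0(J')+s\,\rho_0(J_0),\]
where $\psi_0$ is the induced representation. Since $J'$ is algebraically slice, $\rho_0(J')=0$. This contradicts the choice of $J_0$.
\end{proof}

\end{document}
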